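\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\renewcommand{\tilde}{\widetilde}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The degree of a Fano variety in every characteristic]{A singly exponential bound for the degree of a Fano variety in every characteristic}
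\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Fano variety of dimension $n\geq 2$ over an algebraically closed field of any characteristic satisfies $(-K_X)^n<n^{2n^2}$. The bound of Koll\'ar, Miyaoka, and Mori is doubly exponential in $n$ and requires characteristic zero. The main step is to join any two points by a chain of rational curves of anticanonical degree at most $2n$, which is optimal. The argument needs no free curves. It works with rational maps from a formal surface germ, and with deformations of a rational curve that are allowed a pole.
\end{abstract}

\maketitle

Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$, and assume that $X$ is Fano, meaning that $-K_X$ is ample. Our purpose is to bound the degree $(-K_X)^n$ in terms of $n$ alone, with no hypothesis on the characteristic of $k$ or on the Picard number.

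\begin{thm*}
Any two points of $X$ are joined by a chain of rational curves of total anticanonical degree at most $2n$. Every divisor in $|-jK_X|$, for $j\geq1$, has multiplicity less than $j\,n^{2n}$ at every point, and
\[
  (-K_X)^n<n^{2n^2}.
\]
\end{thm*}

These statements are Theorems~\ref{t.chain} and~\ref{t.degree}. The constant $2n$ is attained by $(\PP^1)^n$. The degree bound is optimal up to a logarithmic factor in the exponent: for even $n$ there are toric Fano varieties of degree more than $2^{n(n-2)/4}$ (Appendix~\ref{app:tower}). We do not know whether the logarithm can be removed.

In characteristic zero, the degree was bounded by Nadel and Campana for Picard number one \cite{nadel,c1}, and by Koll\'ar, Miyaoka, and Mori in general \cite{kmm}. The general bound, as worked out in \cite[Chapter~5]{debarre}, is
\[
  (-K_X)^n\leq\Bigl(3\,(2^n-1)\,(n+1)^{(n+1)(2^n-1)}\Bigr)^n.
\]
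Its proof has two halves. First, two general points are joined by a chain of at most $2^n-1$ rational curves, each of degree at most $n+1$. Then free rational curves are attached to the chain, and the result is smoothed to an irreducible curve. Each link multiplies the degree by a large factor, so the length of the chain is responsible for the second exponential.

The first half works in every characteristic. The second depends on a supply of free curves, which comes from generic smoothness; see \cite{lt} for the difficulties this causes in characteristic $p$. There, smooth Fano threefolds have been studied through classification (see \cite{sb,kt} and their references). Recent boundedness theorems treat threefolds in large characteristic \cite{jiang}, and globally $F$-regular Fano varieties whose $F$-signature is bounded below \cite{fsig}. We are not aware of a published degree bound that covers all smooth Fano varieties of a given dimension in positive characteristic.

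We replace both halves by arguments that are independent of the characteristic. The first uses \emph{wedges}, by which we mean rational maps from $\Spec k[[s,t]]$ to $X$. (The word comes from Lejeune-Jalabert's work on the Nash problem \cite{lj}.) A wedge is a family of discs that develops a tree of rational curves at $s=0$. In \S\ref{sec:exist} we show that two points joined by a rational chain are also joined by a wedge: the general disc passes through both points, at two marked points that collide in the limit. In \S\ref{sec:minimal} we show that a wedge whose tree has anticanonical degree greater than $2n$ can be replaced by one with a smaller tree. This is a dimension count, made in a finite-dimensional model of the kind Drinfeld used to prove the Grinberg--Kazhdan theorem \cite{drinfeld,gk}. Degenerations of marked curves also give the sharp bend-and-break estimates of Jovinelly, Lehmann, and Riedl \cite{jlr}. The advantage of discs is that they deform without obstruction on any smooth variety.

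The second half is replaced by an inequality, proved in \S\ref{sec:mult}, between the multiplicities of a divisor at the two ends of one link. We deform the link while allowing one local coordinate to acquire a pole, which plays the role of the free curves attached in \cite{kmm}. The two ingredients are combined in \S\ref{sec:degree}. The bound on chains holds more generally in the fibers of any morphism for which $-K_X$ is relatively nef, and we prove it in that form.

\section{Background}

From now on $X$ is any smooth connected projective variety of dimension $n\geq1$ over $k$; the Fano condition returns in \S\ref{sec:degree}. Points of $X$ are closed points.

\subsection{Chains of rational curves}

A \emph{chain} from $y_1$ to $y_2$ consists of points $p_0=y_1,p_1,\ldots,p_\ell=y_2$, with $p_{i-1}\neq p_i$, and rational curves $C_i\subseteq X$ containing $p_{i-1}$ and $p_i$. Its \emph{degree} is $\sum_i(-K_X\cdot C_i)$. If a connected union of rational curves contains $y_1\neq y_2$, then it contains a chain between them in which the $C_i$ are distinct and the $p_i$ are distinct: take one with the fewest links.

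For $f\colon\PP^1\to X$ with $f(0)\neq f(\infty)$, let $\Hom_f$ be the scheme of morphisms $\PP^1\to X$ that agree with $f$ at $0$ and $\infty$. Rescaling the source shows that $\dim_{[f]}\Hom_f\geq1$, and we call $f$ \emph{rigid} if equality holds. We use three known results, all valid in any characteristic.

\begin{enumerate}[(A)]
\item If $X$ is Fano, any two points of $X$ are joined by a chain \cite{c2,kmm}; see \cite[Theorem~V.2.13]{kollar}.
\item We have $\dim_{[f]}\Hom_f\geq \deg f^*(-K_X)-n$ \cite{mori}.
\item If $f$ is not rigid, then $f_*[\PP^1]$ is numerically equivalent to a reducible or nonreduced effective cycle of rational curves, whose support is connected and contains $f(0)$ and $f(\infty)$ \cite{mori}; see \cite[Proposition~3.2]{debarre}.
\end{enumerate}

\subsection{Wedges}\label{ss.wedge}

Let $\Lambda=k[[s,t]]$, with maximal ideal $\mm$. Put $S=\Spec\Lambda$ and $U=S\smallsetminus\{\mm\}$. Every line bundle on $U$ is trivial, and $\Gamma(U,\OO)=\Lambda$.

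A \emph{wedge} is a $k$-morphism $f\colon U\to X$. If $X\subseteq\PP^N$, a wedge is given by a vector in $\Lambda^{N+1}$ that satisfies the homogeneous equations of $X$ and whose entries have no common factor. It extends to a morphism $f\colon\tilde S\to X$, where $\tilde S\to S$ is a nonempty sequence of blowups at closed points. The exceptional locus is a connected union of curves $E\cong\PP^1$. We have $H^1(\tilde S,\OO)=0$, and $H^2$ vanishes for all coherent sheaves on $\tilde S$. Hence the vanishing of $H^1$ passes to quotients, and it holds for every globally generated coherent sheaf.

Write $\dv(s)=B+\sum_E n_EE$ on $\tilde S$, where $B\cong\Spec k[[t]]$ is the strict transform of $\{s=0\}$ and all $n_E\geq1$. The \emph{center} of $f$ is the image of the closed point of $B$, and the \emph{cycle} of $f$ is
\[
  \beta(f)=\sum_E n_E\,f_*[E].
\]
Neither changes under further blowups.

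Let $y_1\neq y_2$ be points of $X$. We say $f$ \emph{joins $y_1$ to $y_2$} if, for some $\sigma\in s\,k[[s]]$, it maps $\{t=0\}\cap U$ to $y_1$ and $\{t=\sigma\}\cap U$ to $y_2$. In that case the image of the exceptional locus contains both points. It therefore equals the support of $\beta(f)$, which is a connected union of rational curves through $y_1$ and $y_2$.

\begin{lemma}\label{l.order}
Let $\delta$ be a section of a line bundle $M$ on $X$, and let $\phi\in\Lambda$ represent $f^*\delta$ in a trivialization of $f^*M$ on $U$. Then
\[
  \ord_t\phi(0,t)\geq M\cdot\beta(f),
\]
with equality if $\delta$ does not vanish at the center of $f$.
\end{lemma}

\begin{proof}
The trivialization is a rational section of $f^*M$ on $\tilde S$, whose divisor $\Gamma$ is exceptional. Since $\Gamma\cdot\dv(s)=0$, we have
\[
  \Gamma\cdot B=-\sum n_E\,(\Gamma\cdot E)=-M\cdot\beta(f).
\]
The order of vanishing of $f^*\delta|_B$ is $\ord_t\phi(0,t)+\Gamma\cdot B$.
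\end{proof}

\subsection{Projection to a hypersurface}

Let $H$ be very ample, with $l=H^n\geq2$. Let $Y$ be the complement of the vertex in the affine cone over $X$ for the embedding given by $H$. It is smooth of dimension $n+1$, and sections of $H$ are functions on $Y$.

\begin{lemma}\label{l.project}
Given $y_0,y_1,y_2\in X$, there are sections $g=(g_0,\ldots,g_n)$ and $w$ of $H$, and a homogeneous polynomial $F(G_0,\ldots,G_n,W)$ of degree $l$, monic in $W$, with the following properties. Here $F'=\partial F/\partial W$.
\begin{enumerate}[\rm(i)]
\item The map $g\colon Y\to\AA^{n+1}\smallsetminus\{0\}$ is finite, and $F(g,w)=0$.
\item The map $(g,w)$ is an isomorphism from $Y^\circ=\{F'(g,w)\neq0\}$ onto $\{F=0,\ F'\neq0\}\subseteq\AA^{n+2}$.
\item The open set $Y^\circ$ contains the fibers over $y_0,y_1,y_2$.
\item The Jacobian of $g$ is the pullback of a section $\delta$ of $K_X+(n+1)H$ that does not vanish at $y_0$.
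\end{enumerate}
\end{lemma}

\begin{proof}
A general $g$ defines a finite flat map $X\to\PP^n$ of degree $l$ that is \'etale at the three points. The map in (i) is its base change, which gives (iv). Choose points $\hat y_i\in Y$ over the $y_i$. For general $w$, the value $w(\hat y_i)$ differs from the values of $w$ at the other points of the fiber of $g$ through $\hat y_i$.

Let $F$ be the characteristic polynomial of $w$ acting on $g_*\OO_Y$. On a fiber of $g$, a simple root of $F$ is the value of $w$ at exactly one point, and that point is reduced. Conversely, a reduced point whose $w$-value is not repeated gives a simple root. This proves (iii). It also shows that the map in (ii) is bijective; note that its target has no point with $G=0$, because $l\geq2$. The source and target are both \'etale over $\AA^{n+1}$, so the map is an isomorphism.
\end{proof}

\section{Wedges through two points}\label{sec:exist}

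A given chain need not be smoothable. We will nevertheless find a wedge whose cycle is supported on it, by letting the links appear with large multiplicities. Fix an embedding $X\subseteq\PP^N$, and fix $j_0\geq1$ such that $T_X(j-1)$ is globally generated for all $j\geq j_0$.

\subsection{Correcting an approximate wedge}

The next lemma is an approximation statement in the spirit of \cite{elkik}. What matters for us is that the required precision $j_0$ depends only on $X$.

\begin{lemma}\label{l.correct}
Let $x\in\Lambda^{N+1}$ be a vector whose entries generate an $\mm$-primary ideal. Choose $\tilde S\to S$ on which this ideal becomes $\OO(-Z)$, and let $\varphi\colon\tilde S\to\PP^N$ be the resulting morphism. Let $\Sigma_1$ and $\Sigma_2$ be the strict transforms of $\{t=0\}$ and $\{t=\tau\}$, where $\tau\in s\,k[[s]]$. Assume that $\varphi$ maps the scheme $j_0Z$ into $X$, and maps $\Sigma_1,\Sigma_2$ to distinct points $y_1,y_2\in X$. Then there is a wedge joining $y_1$ to $y_2$ whose cycle is supported on $\varphi(Z)$.
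\end{lemma}

\begin{proof}
The curves $\Sigma_1$ and $\Sigma_2$ are disjoint; put $\Sigma=\Sigma_1+\Sigma_2$. The line bundle $\OO(-Z)=\varphi^*\OO(1)$ is globally generated, so it has no $H^1$. A linear form vanishing at only one of $y_1,y_2$ gives a section of $\OO(-Z)$ that is zero on one component of $\Sigma$ and generates on the other. Since $\Lambda$ surjects onto each $\Gamma(\Sigma_i,\OO)=k[[s]]$, the restriction map from $H^0(\tilde S,\OO(-Z))$ to $H^0(\Sigma,\OO(-Z))$ is onto. Therefore
\begin{equation}\label{e.vanish}
  H^1(\tilde S,\OO(-Z-\Sigma))=0.
\end{equation}

The divisors $Z$ and $\Sigma$ have no common component, so $\varphi$ maps $j_0Z+\Sigma$ into $X$. For $j\geq j_0$, the obstruction to extending this map from $jZ+\Sigma$ to $(j+1)Z+\Sigma$, as a map to $X$, lies in $H^1$ of the sheaf
\[
 (\varphi|_Z)^*T_X\otimes\OO(-jZ-\Sigma)\;\cong\;(\varphi|_Z)^*\bigl(T_X(j-1)\bigr)\otimes\OO(-Z-\Sigma).
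\]
This is a quotient of a sum of copies of $\OO(-Z-\Sigma)$, so the obstruction vanishes by \eqref{e.vanish}.

We obtain compatible maps $jZ\to X$ for all $j$. The $Z$-adic and $\mm$-adic topologies on $\tilde S$ agree, so by \cite[Th\'eor\`eme~5.4.1]{ega} these maps come from a morphism $f\colon\tilde S\to X$. It agrees with $\varphi$ on $Z$. On $\Sigma_i$ it equals $y_i$ to all orders, hence identically.
\end{proof}

\subsection{Adding a link}

\begin{lemma}\label{l.link}
Let $y_1,y,y_2$ be distinct points, let $f_0$ be a wedge joining $y$ to $y_2$, and let $C$ be a rational curve through $y_1$ and $y$. Then there is a wedge joining $y_1$ to $y_2$ whose cycle is supported in the union of $C$ and the support of $\beta(f_0)$.
\end{lemma}

\begin{proof}
Choose $r\geq2$ such that the ideal of $X$ is generated by forms of degree at most $r-j_0$. Fix a vector $\hat y$ over $y$, and a linear form $\lambda$ that vanishes at $y_2$ and has $\lambda(\hat y)=1$. Parametrize $C$ by a vector $c(u,t)$ of binary forms of degree $d$ with no common zero, such that $c(0,1)=\hat y$ and $c(1,0)$ lies over $y_1$.

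Take an integer $Q\geq rd$ that is invertible in $k$. Substitute $(s^Q,t^Q)$ for $(s,t)$ in a vector representing $f_0$, and call the result $a$. The entries of $a$ generate an ideal containing a power of $\mm$, and in particular $s^m$ for some $m\geq1$. We have
\[
  a\equiv\alpha\,\hat y \pmod{t^Q}
\]
for some $\alpha\in k[[s]]$, which must divide $s^m$. If $f_0$ takes the value $y_2$ on $\{t=\sigma\}$, choose $\tau\in s\,k[[s]]$ with $\tau^Q=\sigma(s^Q)$. Then $a(s,\tau)$ lies over $y_2$.

Now set $u=s^{rm}$, write $c=c(u,t)$, and define
\begin{align}
  x&=\lambda(c)\,a+\lambda(a)\bigl(c-\lambda(c)\hat y\bigr)\label{e.outer}\\
   &=\lambda(a)\,c+\lambda(c)\bigl(a-\lambda(a)\hat y\bigr).\label{e.inner}
\end{align}
In the affine chart $\lambda=1$ with origin $y$, this is the sum of $a$ and $c$. It satisfies
\begin{equation}\label{e.cong}
  x\equiv t^da \bmod u,\qquad x\equiv\alpha c \bmod t^Q,\qquad x\equiv\lambda(c)\,a \bmod (t-\tau).
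\end{equation}

Let $v\colon\Lambda\to[0,\infty]$ be a valuation, possibly taking the value $\infty$ on nonzero elements, with $0<v(s)<\infty$ and $v(t)>0$. The value of a vector is the least value of its entries. Thus $v(a)\leq m\,v(s)$ and $v(c)=d\min\{v(u),v(t)\}$ are finite. There are two cases.
\begin{itemize}
\item If $v(u)>v(t)$, then $v(\lambda(c))=d\,v(t)<v(c-\lambda(c)\hat y)$. So the first term of \eqref{e.outer} has strictly smaller value than the second.
\item If $v(u)\leq v(t)$, then $v(t^Q)>m\,v(s)\geq v(\alpha)$, and hence $v(\lambda(a))=v(a)<v(a-\lambda(a)\hat y)$. So the first term of \eqref{e.inner} has strictly smaller value than the second.
\end{itemize}
In both cases
\begin{equation}\label{e.value}
  v(x)=v(a)+v(c)\leq m\,v(s)+d\min\{v(u),v(t)\}.
\end{equation}

The entries of $x$ lie in $\mm$, and by \eqref{e.cong} they are not all divisible by $s$. They have no other common prime factor either. Indeed, the order of vanishing on the normalization of the corresponding branch would give $v(x)=\infty$, against \eqref{e.value}. So they generate an $\mm$-primary ideal, and we may use the notation of Lemma~\ref{l.correct}. By \eqref{e.cong}, $\varphi$ maps $\Sigma_1$ to $y_1$ and $\Sigma_2$ to $y_2$.

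Let $\Phi$ be a form of degree $j\leq r-j_0$ vanishing on $X$. By \eqref{e.cong}, $\Phi(x)$ is divisible by $u$ and by $t^Q$, hence by their product. For an exceptional curve $E$ and $v=\ord_E$, we get from \eqref{e.value}
\[
  v(\Phi(x))\geq rm\,v(s)+rd\,v(t)\geq r\,v(x).
\]
So $\varphi^*\Phi$, as a section of $\OO(-jZ)$, vanishes on $(r-j)Z$. Thus $\varphi$ maps $j_0Z$ into $X$, and Lemma~\ref{l.correct} applies.

It remains to locate $\varphi(Z)$. At the generic point of $E$, the two cases above show that $\varphi$ takes the same value as the map defined by $a$ or by $c$. In the first case $\varphi(E)$ lies in the image of the exceptional locus of $f_0$, and in the second it lies in $C$.
\end{proof}

\begin{proposition}\label{p.exist}
If distinct points $y_1,y_2$ are joined by a chain, they are joined by a wedge whose cycle is supported in that chain.
\end{proposition}

\begin{proof}
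We may assume the points $p_i$ are distinct. Parametrize $C_\ell$ by binary forms $c(s,t)$, with $c(1,0)$ over $p_{\ell-1}$ and $c(1,1)$ over $p_\ell$. This is a wedge joining $p_{\ell-1}$ to $y_2$, with $\sigma=s$. Add the links $C_{\ell-1},\ldots,C_1$ in turn, using Lemma~\ref{l.link}.
\end{proof}

\section{Lowering the degree of a wedge}\label{sec:minimal}

The wedges just constructed have very large degree. The next proposition corrects this.

\begin{proposition}\label{p.lower}
Let $H$ be ample on $X$, and let $f$ be a wedge joining $y_1$ to $y_2$ with $-K_X\cdot\beta(f)>2n$. Then there is a wedge $f'$ joining $y_1$ to $y_2$ with $H\cdot\beta(f')<H\cdot\beta(f)$.
\end{proposition}

The idea is to let the general disc of $f$ move among all discs through $y_1$ and $y_2$. The collision of the two marked points is a single equation. Under the hypothesis, its solutions are too numerous for all of them to carry a tree as large as that of $f$.

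\begin{proof}
We may replace $H$ by a multiple, so that Lemma~\ref{l.project} applies; we use it with $y_0$ the center of $f$. Let $L_1,L_2\subseteq\AA^{n+2}$ be the lines spanned by the images, under $(g,w)$, of the fibers over $y_1,y_2$. Set
\[
  \beta=\beta(f),\qquad e=H\cdot\beta,\qquad b=(l-1)e,\qquad M=3b+2.
\]

\medskip
\noindent{\it Step 1: a parameter space.}
Let $P\cong\AA^{b+1}$ be the space of pairs $(\sigma,q)$, where $\sigma$ is a scalar and $q$ is a monic polynomial of degree $b$ in $t$. Put
\[
  h=t\,(t-\sigma)\,q,
\]
so that $q^2h$ has degree $M$. Let $\ZZ$ be the scheme of quadruples $(\sigma,q,G,W)$, where $G$ is an $(n+1)$-tuple of polynomials of degree less than $M$, and $W$ is a polynomial of degree less than $\deg(qh)$, subject to three conditions:
\begin{enumerate}[(a)]
\item $F'(G,W)$ is divisible by $q$, and the quotient is invertible modulo $h$;
\item $F(G,W)$ is divisible by $q^2h$;
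\item $(G,W)|_{t=0}\in L_1$ and $(G,W)|_{t=\sigma}\in L_2$.
\end{enumerate}
This is a locally closed subscheme of an affine space. By Taylor's formula, the three conditions taken together depend only on $G$ modulo $q^2h$ and $W$ modulo $qh$.

Points of $\ZZ$ give exact solutions of $F=0$ near $t=0$. Take a point with values in $R=k$ or $R=k[[s]]$, and write $F(G,W)=q^2h\,\alpha$ and $F'(G,W)=q\,\epsilon$. Then $\epsilon$ is a unit of $R[[t]]$, and for an unknown $\xi$,
\[
  F(G,W+qh\,\xi)=q^2h\,\bigl(\alpha+\epsilon\,\xi+h\,\xi^2(\cdots)\bigr).
\]
Since $t$ divides $h$, Hensel's lemma provides $\tilde W\in R[[t]]$ with
\begin{equation}\label{e.hensel}
  F(G,\tilde W)=0,\qquad \tilde W\equiv W \bmod qh,\qquad F'(G,\tilde W)=q\cdot(\text{unit}).
\end{equation}

\medskip
\noindent{\it Step 2: the locus where the degree does not drop.}
Let $\ZZ_e\subseteq\ZZ$ be the closed subset where $\sigma=0$ and $t^e$ divides $G$. Consider a $k$-point of $\ZZ_e$. Since $F$ is homogeneous and monic, $\tilde W/t^e$ is integral over $k[[t]]$, so $t^e$ divides $\tilde W$. Then $t^b$ divides $F'(G,\tilde W)$, and \eqref{e.hensel} forces $q=t^b$. It follows that $W$ is a truncation of one of the finitely many roots of $F(G,\cdot\,)$. So $G$ determines the point up to finitely many choices, and
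\begin{equation}\label{e.upper}
  \dim\ZZ_e\leq(n+1)(M-e).
\end{equation}

\medskip
\noindent{\it Step 3: a large family through $f$.}
Let $\YY_0$ be the scheme of triples $(\sigma,q,\bar x)$, where $\bar x$ is a morphism from the finite scheme $\{q^2h=0\}\subseteq\AA^1$ to $Y$. It is a Weil restriction of the smooth quasi-projective variety $Y$, so it is smooth over $P$ of relative dimension $(n+1)M$ \cite[\S7.6]{blr}. Given such a triple, let $G$ and $W$ be the remainders of $g(\bar x)$ modulo $q^2h$ and of $w(\bar x)$ modulo $qh$. Let $\YY\subseteq\YY_0$ be the locus where (a) and (c) hold. Condition (b) then follows from $F(g,w)=0$, and we have a morphism over $P$,
\[
  \rho\colon\YY\to\ZZ.
\]

Condition (a) consists of $b$ equations and an open condition. By Lemma~\ref{l.project}, condition (c) says that $\bar x(0)$ and $\bar x(\sigma)$ lie over $y_1$ and $y_2$; locally this is $2n$ equations. So every component of $\YY$ has dimension at least
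\begin{equation}\label{e.Y}
  1+(n+1)M-2n.
\end{equation}

Lift $f$ to $x\colon U\to Y$. By Lemma~\ref{l.order}, the series $F'(g(x),w(x))$ has order $b$ modulo $s$. It is therefore a unit times a Weierstrass polynomial $q\in k[[s]][t]$ of degree $b$. Take $\sigma\in s\,k[[s]]$ such that $f$ maps $\{t=\sigma\}$ to $y_2$. Weierstrass division gives $\Lambda/(q^2h)=k[[s]][t]/(q^2h)$. Hence the remainders of $g(x)$ and $w(x)$ define a $k[[s]]$-point $\zeta$ of $\ZZ$, whose closed point has $\sigma=0$. After inverting $s$, the restriction of $x$ to $\{q^2h=0\}$ defines a point $\eta$ of $\YY$ over $K=k((s))$, and $\rho(\eta)$ is the generic point of $\zeta$.

We bound the fiber of $\rho$ at $\eta$ by the order of the Jacobian, as in \cite{dl}. Over the principal ideal domain $\Lambda'=\Lambda[1/s]$, the differential
\[
  dg\colon x^*T_Y\to(\Lambda')^{n+1}
\]
is a map of free modules of rank $n+1$, with determinant $f^*\delta$. By Weierstrass preparation and Lemma~\ref{l.order}, its cokernel has dimension
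\[
  \dim_K\Lambda'/(f^*\delta)=K_X\cdot\beta+(n+1)e.
\]
The relative tangent space of $\rho$ at $\eta$ lies in the kernel of $dg$ modulo $q^2h$. That kernel has the same dimension as the cokernel of $dg$ modulo $q^2h$, which is at most $K_X\cdot\beta+(n+1)e$.

Choose a component of $\YY$ containing $\eta$, and let $\TT\subseteq\ZZ$ be the closure of its image. By \eqref{e.Y} and the semicontinuity of fiber dimension,
\[
  \dim\TT\geq1+(n+1)(M-e)+(-K_X\cdot\beta-2n).
\]
The variety $\TT$ meets $\{\sigma=0\}$, because it contains $\zeta$. So the intersection has dimension at least $\dim\TT-1$, which by hypothesis exceeds the bound in \eqref{e.upper}. We conclude that there is a $k$-point $z\in\TT$ at which $\sigma=0$ and $t^e$ does not divide $G$.

\medskip
\noindent{\it Step 4: the new wedge.}
The locus in $\ZZ$ where $G$ and $h$ have no common zero is open and contains $\rho(\YY)$, so it meets $\TT$. Choose a $k[[s]]$-point $(\sigma,q,G,W)$ of $\TT$ with closed point $z$ and generic point in this locus. Then $\sigma\in s\,k[[s]]$, and the ideal of $\Lambda$ generated by $G$ and $h$ contains a power of $s$. Let $\tilde W\in\Lambda$ be as in \eqref{e.hensel}.

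A common prime factor of the entries of $G$ would divide $\tilde W$, hence $F'(G,\tilde W)$, hence $q$ and $h$. It would then be $s$, which is impossible because $q$ is monic. So $G$ is a morphism $U\to\AA^{n+1}\smallsetminus\{0\}$. By Lemma~\ref{l.project}(ii), the pair $(G,\tilde W)$ lifts it to $Y$ at the generic point of $U$. The lift extends over $U$, since $U$ is normal and $g$ is finite. Let $f'\colon U\to X$ be the resulting wedge.

On $\{t=0\}\cap U$ and $\{t=\sigma\}\cap U$, the vector $(G,\tilde W)$ is nonzero and lies on $L_1$ and $L_2$, respectively. So $f'$ joins $y_1$ to $y_2$. Finally, Lemma~\ref{l.order} gives
\[
  H\cdot\beta(f')\leq\min_i\,\ord_tG_i(0,t)<e. \qedhere
\]
\end{proof}

\section{Multiplicities along a rigid curve}\label{sec:mult}

If a curve is not contained in a divisor $D$, their intersection number bounds the multiplicity of $D$ at each point of the curve. The links of a chain may well lie in $D$, and we need a substitute for this bound.

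\begin{proposition}\label{p.mult}
Let $f\colon\PP^1\to X$ be rigid, and let $d=\deg f^*(-K_X)$. For every effective divisor $D$ on $X$,
\[
  \mult_{f(\infty)}D\;\leq\;\deg f^*\OO(D)+(n+1-d)\,\mult_{f(0)}D.
\]
\end{proposition}

Equality holds, for example, when $D=f(\PP^1)$ is a smooth rational curve of negative self-intersection on a surface.

\begin{proof}
Put $\kappa=n+1-d$, which is nonnegative by (B), and put $m=\mult_{f(0)}D$. Choose a neighborhood $V$ of $f(0)$, not containing $f(\infty)$, on which $D$ has an equation $\psi$ and there are \'etale coordinates $z_1,\ldots,z_n$ vanishing at $f(0)$. After a linear change of coordinates, Weierstrass preparation in $k[[z_1,\ldots,z_n]]$ gives
\begin{equation}\label{e.weier}
  \psi=(\text{unit})\cdot\Psi,\qquad \Psi=z_1^m+\sum_{i=1}^mc_i(z_2,\ldots,z_n)\,z_1^{m-i},\qquad c_i(0)=0.
\end{equation}

Let $t$ be the coordinate on $\PP^1$, and let $A=\PP^1\smallsetminus\{0\}$. For a local Artinian $k$-algebra $R$ with residue field $k$, let $\FF(R)$ be the set of deformations $\varphi\colon A_R\to X$ of $f|_A$ that send $\infty$ to $f(\infty)$, and whose Laurent expansions at $0$ satisfy
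\begin{equation}\label{e.pole}
  \varphi^*z_1\in t^{-\kappa}R[[t]],\qquad \varphi^*z_i\in t\,R[[t]]\quad\text{for }i\geq2.
\end{equation}
Let $\EE$ be the vector bundle on $\PP^1$ that equals $f^*T_X(-\infty)$ on $A$, and has the basis $t^{-\kappa}\partial_{z_1},\,t\partial_{z_2},\ldots,t\partial_{z_n}$ near $0$. Then
\[
  \chi(\EE)=d+\kappa-(n-1)=2.
\]

Along a small extension of $R$ with kernel $I$, a deformation $\varphi$ lifts locally on $\PP^1$. On $A$ this holds because $X$ is smooth. On $f^{-1}(V)$, one lifts the regular functions $t^\kappa\varphi^*z_1$ and $t^{-1}\varphi^*z_i$, and uses the fact that the coordinates are \'etale. The local lifts form a torsor under $\EE\otimes I$. So $\FF$ has tangent space $H^0(\EE)$ and obstruction space $H^1(\EE)$. It also commutes with fiber products of Artinian rings, so it is pro-represented by a complete local ring $R_\FF$ \cite{schlessinger}. The usual count of generators and relations, as in \cite{mori}, gives
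\[
  \dim R_\FF\geq h^0(\EE)-h^1(\EE)=2.
\]

Consider the coefficients of $t^{-\kappa},\ldots,t^0$ in $\varphi^*z_1$. They vanish exactly when $\varphi$ extends across $0$ with value $f(0)$. So they cut out the completion of $\Hom_f$ at $[f]$, which has dimension one. Hence there is a local homomorphism $R_\FF\to k[[s]]$ that does not kill all of them. For the corresponding formal deformation $\varphi$, we have $\varphi^*z_i\in t\Lambda$ for $i\geq2$, and
\[
  \varphi^*z_1=t^{-\kappa'}\theta,\qquad\text{with }\ 0\leq\kappa'\leq\kappa,\quad\theta\in\Lambda,\quad\theta(s,0)\neq0.
\]

We compute $\varphi^*\psi$ in $k((t))[[s]]$. Modulo any power of $s$, the series $\varphi^*z_i$ are topologically nilpotent for the $t$-adic topology, so they can be substituted into \eqref{e.weier}. The result is $\varphi^*\psi$, by the uniqueness of lifts along an \'etale map. Now $t^{\kappa'm}\,\Psi(\varphi^*z)$ lies in $\Lambda$ and is congruent to $\theta^m$ modulo $t$, so it is nonzero. The unit in \eqref{e.weier} reduces modulo $s$ to a unit of $k[[t]]$. Thus $\varphi^*\psi\neq0$, and its leading coefficient as a series in $s$ has a pole of order at most $\kappa m$ at $t=0$.

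It follows that the canonical section of $\OO(D)$ has nonzero pullback under $\varphi$. Its leading coefficient in $s$ is a nonzero section of $f^*\OO(D)$ over $A$, with a pole of order at most $\kappa m$ at $0$. Since $\varphi$ sends $\infty$ to $f(\infty)$, this section vanishes at $\infty$ to order at least $\mult_{f(\infty)}D$. Counting zeros and poles gives $\deg f^*\OO(D)\geq\mult_{f(\infty)}D-\kappa m$.
\end{proof}

\section{The degree bound}\label{sec:degree}

We first record the bound on chains, in its relative form.

\begin{theorem}\label{t.chain}
Let $\pi\colon X\to X'$ be a morphism to a projective variety, and assume that $-K_X\cdot C\geq0$ for every curve $C$ contracted by $\pi$. If two points are joined by a chain in a fiber of $\pi$, they are joined by a chain of degree at most $2n$ in that fiber. In particular, any two points of a smooth Fano variety of dimension $n$ are joined by a chain of degree at most $2n$.
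\end{theorem}

\begin{proof}
We may assume the points are distinct. By Proposition~\ref{p.exist}, they are joined by a wedge $f$ whose cycle is contracted by $\pi$. Choose ample divisors $H_0$ on $X$ and $H'$ on $X'$, and set $H=H_0+N\pi^*H'$ with $N>H_0\cdot\beta(f)$. Repeated use of Proposition~\ref{p.lower} produces a wedge $f'$ joining the two points, with
\[
  -K_X\cdot\beta(f')\leq2n\qquad\text{and}\qquad H\cdot\beta(f')\leq H\cdot\beta(f)<N.
\]
The second inequality shows that $\beta(f')$ is contracted by $\pi$, so its components have nonnegative anticanonical degree. A chain that uses each of them at most once has degree at most $2n$. For the last statement, take $X'$ to be a point and apply (A).
\end{proof}

\begin{theorem}\label{t.degree}
Let $X$ be a smooth Fano variety of dimension $n\geq2$ over an algebraically closed field. For every $j\geq1$, every $D\in|-jK_X|$, and every $y\in X$,
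\[
  \mult_yD\leq j\,(n^{2n}-1).
\]
Consequently $(-K_X)^n\leq(n^{2n}-1)^n<n^{2n^2}$.
\end{theorem}

\begin{proof}
We may assume $y\in D$. Pick a point $p_0\notin D$. Among the chains from $p_0$ to $y$ of least degree, choose one with the largest number of links. Write $d_i=-K_X\cdot C_i\geq1$, so that $\sum d_i\leq2n$ by Theorem~\ref{t.chain}.

Let $f_i\colon\PP^1\to C_i$ be the normalization, with $f_i(0)=p_{i-1}$ and $f_i(\infty)=p_i$. Each $f_i$ is rigid. Otherwise (C) would replace $C_i$ either by a single curve of smaller degree, or by a chain of degree at most $d_i$ with at least two links. Both contradict our choice.

Put $m_i=\frac1j\mult_{p_i}D$, so $m_0=0$. Proposition~\ref{p.mult} gives $m_i\leq d_i+n\,m_{i-1}$. Since $n\geq2$, we have $d_i+1\leq n^{d_i}$, and therefore
\[
  m_i+1\leq n^{d_i}\,(m_{i-1}+1).
\]
Multiplying these inequalities along the chain gives $m_\ell+1\leq n^{2n}$, which is the first assertion.

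Now let $\mu>0$ satisfy $\mu^n<(-K_X)^n$. As $j\to\infty$, the dimension of $H^0(X,-jK_X)$ is asymptotic to $(-K_X)^nj^n/n!$, while vanishing to order at least $j\mu$ at $y$ imposes asymptotically at most $\mu^nj^n/n!$ conditions. So for large $j$ some $D\in|-jK_X|$ has $\mult_yD\geq j\mu$, and hence $\mu\leq n^{2n}-1$.
\end{proof}

\appendix
\section{Fano varieties of large degree}\label{app:tower}

Projective bundles are a standard source of Fano varieties of large degree; see \cite[Chapter~5]{debarre}. The following tower shows that the exponent in Theorem~\ref{t.degree} cannot be of smaller order than $n^2$.

\begin{lem*}
For every even $n\geq2$, there is a smooth toric Fano variety of dimension $n$ with $(-K_X)^n\geq3^n\,2^{n(n-2)/4}$.
\end{lem*}

\begin{proof}
Let $X_1=\PP^2$, with hyperplane class $\xi_1$. Let $X_{i+1}\to X_i$ be the bundle of one-dimensional quotients of $\OO\oplus\OO\oplus\OO(2\xi_i)$, with tautological class $\xi_{i+1}$. Each $\xi_i$ is globally generated and ample over the previous stage. By induction,
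\[
  -K_{X_r}=3\xi_r+\xi_{r-1}+\cdots+\xi_1,
\]
which is ample. The relation $\xi_{i+1}^2(\xi_{i+1}-2\xi_i)=0$ gives $\xi_{i+1}^{2i+2}=4^i\,\xi_i^{2i}$ for the top intersection numbers, so $\xi_r^{2r}=2^{r(r-1)}$. Take $r=n/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{blr} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, {\em N\'eron Models}, Springer, 1990.

\bibitem{c1} F.~Campana, {\em Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel}, Bull. Soc. Math. France 119 (1991), 479--493.

\bibitem{c2} F.~Campana, {\em Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. (4) 25 (1992), 539--545.

\bibitem{debarre} O.~Debarre, {\em Higher-Dimensional Algebraic Geometry}, Universitext, Springer, 2001.

\bibitem{dl} J.~Denef and F.~Loeser, {\em Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999), 201--232.

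\bibitem{drinfeld} V.~Drinfeld, {\em On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{fsig} {\em Effective boundedness of Fano varieties from global $F$-signature}, arXiv:2612.27458.

\bibitem{gk} M.~Grinberg and D.~Kazhdan, {\em Versal deformations of formal arcs}, Geom. Funct. Anal. 10 (2000), 543--555.

\bibitem{ega} A.~Grothendieck, {\em \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).

\bibitem{jiang} X.~Jiang, {\em Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristics}, arXiv:2611.32354.

\bibitem{jlr} E.~Jovinelly, B.~Lehmann, and E.~Riedl, {\em Optimal bounds in bend-and-break}, preprint, 2025.

\bibitem{kt} A.~Kanemitsu and H.~Tanaka, {\em Prime Fano threefolds in positive characteristic}, arXiv:2608.21263.

\bibitem{kollar} J.~Koll\'ar, {\em Rational Curves on Algebraic Varieties}, Springer, 1996.

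\bibitem{kmm} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, {\em Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992), 765--779.

\bibitem{lt} B.~Lehmann and S.~Tanimoto, {\em Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem{lj} M.~Lejeune-Jalabert, {\em Arcs analytiques et r\'esolution minimale des singularit\'es des surfaces quasi-homog\`enes}, in {\em S\'eminaire sur les singularit\'es des surfaces}, Lecture Notes in Math. 777, Springer, 1980, 303--336.

\bibitem{mori} S.~Mori, {\em Projective manifolds with ample tangent bundles}, Ann. of Math. (2) 110 (1979), 593--606.

\bibitem{nadel} A.~M.~Nadel, {\em The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. 4 (1991), 681--692.

\bibitem{schlessinger} M.~Schlessinger, {\em Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968), 208--222.

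\bibitem{sb} N.~I.~Shepherd-Barron, {\em Fano threefolds in positive characteristic}, Compositio Math. 105 (1997), 237--265.

\end{thebibliography}
\end{document}
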